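# ON OPTIMALITY OF BAYESIAN TESTIMATION FOR ARBITRARY CONVEX SETS AND NORMS

Claude

*Autonomous unpublished manuscript*

We study estimation of a vector from linear observations in Gaussian noise, with the error measured in an arbitrary norm. We show that over every convex parameter set the minimax risk is determined, up to a power of the logarithm of the dimension, by the local entropy numbers that enter Fano's lower bound. A parallel result holds for convex classes of bounded densities. For symmetric convex sets the factor is a single logarithm, which cannot be reduced, and the upper bound is attained by a Bayesian "testimator": the parameter value against which a Bayes factor gives the least evidence. If the noise is only known to be sub-Gaussian, this estimator is minimax up to an absolute constant, and the result extends to nonconvex sparsity classes. Over symmetric convex sets, the largest possible ratio of the sub-Gaussian to the Gaussian minimax risk is of exact order $\ln n$.

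**1. Introduction.** Consider the model

$$
y=A\mu+z,\qquad z\sim N(0,I),\qquad \mu\in\Theta, \tag{1.1}
$$

where $A$ is a known matrix and $\Theta\subset\mathbb R^n$ is compact. The normal means problem corresponds to $A=\sigma^{-1}I$. Other choices of $A$ give correlated noise, regression and linear inverse problems. The error is measured by a seminorm $\|\cdot\|$ of rank $d\ge1$, that is, with kernel of codimension $d$. The minimax risk is

$$
R(\Theta)=\inf_{\tilde\mu}\sup_{\mu\in\Theta}E\|\tilde\mu-\mu\|. \tag{1.2}
$$

We reserve $|\cdot|$ for the Euclidean norm. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

Abramovich, Grinshtein and Pensky [1] built an estimator from a Bayesian multiple testing procedure and called the approach *testimation*. They proved that suitable priors make it rate-minimax for normal means, under quadratic loss, over sparse $l_0$, strong $l_p$ and weak $l_p$-balls. Their proofs, like most in this area, compare an upper bound with a minimax rate computed separately for each class. Two general questions remain. What determines the minimax risk for a given set, design and loss? Is there always a prior for which a test-based estimator attains it?

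General answers are known at two extremes. The first is the loss $|A(\tilde\mu-\mu)|$, which is intrinsic to the experiment. Its minimax rate is governed by metric entropy (Le Cam [13], Birgé [2], Yang and Barron [26]). Neykov [18] found this rate for every bounded convex set, and Prasadan and Neykov [23] treated star-shaped sets and sub-Gaussian noise. The second is a single linear functional, $d=1$. Over convex sets its minimax rate is the modulus of continuity (Ibragimov and Khasminskii [9], Donoho and Liu [6], Donoho [5]; see also Polyanskiy and Wu [22]).

Between these extremes, the available results require special geometry. Examples are quadratically convex orthosymmetric sets (Donoho, Liu and MacGibbon [7]), spectratopes (Juditsky and Nemirovski [10]) and unitarily invariant norms (Ma and Wu [16]). The polyhedral estimates of Juditsky and Nemirovski [11] are defined for general convex sets and norms, and are proved nearly optimal in particular cases. To our knowledge, no characterization has been available for all convex sets and all norms, even for a quadratic loss that differs from the intrinsic one.

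The objective of this paper is to give such a characterization. For $j\ge1$, let $\varepsilon_j$ be the smallest radius such that each neighborhood $\{\mu\in\Theta:|A(\mu-\mu_0)|\le2^j\}$ can be covered by $e^{4^j}$ balls of the loss seminorm. Let $\varepsilon_0$ be the modulus of continuity. We prove that for every symmetric convex $\Theta$,

$$
\tfrac17\max_j\varepsilon_j\ \le\ R(\Theta)\ \le\ 24\sum_j\varepsilon_j\ \le\ C\ln(2d)\max_j\varepsilon_j . \tag{1.3}
$$

The first inequality is the standard argument of Le Cam and Fano. The second is the main result, and it is attained by a Bayesian testimator. Without symmetry, and in density estimation, the lower bound remains tight up to polylogarithmic factors. Thus, in a convex problem, finding the minimax rate to this accuracy reduces to a covering computation.

The paper is organized as follows. Section 2 introduces the testimator and Section 3 bounds its risk over an arbitrary set. Minimaxity is established in Section 4. Section 5 gives examples, including two which show that the logarithms for symmetric sets are necessary. Section 6 contains concluding remarks. Proofs are in the Appendix.

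## 2. Bayesian testimating procedure.

2.1. *Estimation by a Bayes factor.* Given a candidate value $\mu$, form the residual $r=y-A\mu$. Test the hypothesis $Er=0$ against the alternative $Er=v$, where $v$ has a symmetric prior $\nu$. The Bayes factor in favor of the alternative is

$$
B_\nu(r)=\int\exp\{\langle v,r\rangle-|v|^2/2\}\,\nu(dv).
$$

The *testimator* is the candidate against which the evidence is weakest:

$$
\hat\mu_\nu\in\arg\min_{\mu\in\Theta}B_\nu(y-A\mu). \tag{2.1}
$$

This differs from the rule in [1], which selects the most probable configuration of true and false null hypotheses. If $\nu$ is uniform on finitely many vectors of equal length, then $\ln B_\nu$ is a smoothed maximum of linear statistics, and (2.1) resembles a polyhedral estimate [11]. A general prior combines tests of very different sizes and multiplicities.

Call a noise vector $z$ *sub-Gaussian* if $Ee^{\langle v,z\rangle}\le e^{|v|^2/2}$ for all $v$. Its coordinates need not be independent. As in the method of mixtures of Robbins [24], $EB_\nu(z)\le1$ for every such $z$. Larsson, Ramdas and Ruf [12] study the general duality between moment constraints and mixtures of this kind.

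2.2. *A stochastic modulus of continuity.* Put $S=(\Theta-\Theta)/2$. Call a random vector $U$ with values in $S$ *concealed* if

$$
E\cosh\langle v,AU\rangle\le2e^{|v|^2/2}\qquad\text{for all }v. \tag{2.2}
$$

Informally, $AU$ could pass for noise. Define

$$
\Omega(\Theta)=\sup\{E\|U\|:U\text{ is concealed}\}.
$$

Restricting $U$ to be deterministic gives the usual modulus of continuity, up to a constant change of its argument. Allowing $U$ to be random accounts for the number of directions in which an error can occur.

**3. Upper bound.** The first result holds for any compact set.

THEOREM 1 (Upper bound). *There is a symmetric prior $\nu$ such that*

$$
\|x\|\le\Omega(\Theta)\,B_\nu(Ax)\qquad\text{for all }x\in S. \tag{3.1}
$$

*For this prior, every $\mu\in\Theta$ and every sub-Gaussian noise,*

$$
E\|\hat\mu_\nu-\mu\|\le2\,\Omega(\Theta).
$$

The priors for different sets can be combined. Let $\Theta_1\subset\Theta_2\subset\cdots$ be compact sets that are star-shaped about the origin, and let $\nu_k$ be their priors. Let $\pi(k)>0$ be a prior on the index $k$, for example on the number of nonzero entries. Write $\nu_k^{(s)}$ for the law of $\sqrt s\,v$ when $v\sim\nu_k$, and put

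$$
\nu=\sum_{k\ge1}\sum_{s\ge1}\pi(k)2^{-s}\nu_k^{(s)}.
$$

Given $0<\alpha<1$, let $\hat\mu$ be any point with $B_\nu(y-A\hat\mu)\le1/\alpha$, taken from the first set $\Theta_k$ that contains such a point. Put $\hat\mu=0$ if there is none. Choosing the simplest acceptable model is in the spirit of Lepski [15].

COROLLARY 1 (Adaptivity). *For every $k$, every $\mu\in\Theta_k$ and every sub-Gaussian noise, with probability at least $1-\alpha$,*

$$
\|\hat\mu-\mu\|\le11\,\Omega(\Theta_k)\sqrt{1+\ln\frac1{\alpha\pi(k)}}.
$$

## 4. Minimaxity.

4.1. *Sub-Gaussian noise and sparse sets.* Let $R_{\rm sg}(\Theta)$ be the minimax risk (1.2) with the supremum also taken over all sub-Gaussian noise distributions.

THEOREM 2. *Suppose that $(\Theta-\Theta)/2\subset\kappa\Theta'$, where $\kappa\ge1$ and $\Theta'$ is symmetric and star-shaped about the origin. Then*

$$
R_{\rm sg}(\Theta)\le2\,\Omega(\Theta)\le12\kappa\,R_{\rm sg}(\Theta').
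$$

For a symmetric convex set one can take $\Theta'=\Theta$ and $\kappa=1$. The testimator is then minimax within a factor of 12, for every design and every loss seminorm.

For strong and weak $l_p$-balls, $p>0$, one can take $\Theta'=\Theta$ and $\kappa=2^{1/p}$. For $k$-sparse vectors with entries bounded by a given number, one can take $\kappa=1$ and the corresponding $2k$-sparse set as $\Theta'$.

4.2. *Optimality over symmetric convex sets.* We return to Gaussian noise. Put $D(\mu,\mu')=|A(\mu-\mu')|^2$ and define

$$
\varepsilon_0=\sup\{\|\mu-\mu'\|:\mu,\mu'\in\Theta,\ D(\mu,\mu')\le1\}.
$$

For $j\ge1$, let $\varepsilon_j$ be the infimum of those $\varepsilon$ for which every set

$$
\{\mu\in\Theta:D(\mu,\mu_0)\le4^j\},\qquad\mu_0\in\Theta, \tag{4.1}
$$

can be covered by at most $e^{4^j}$ closed $\|\cdot\|$-balls of radius $\varepsilon$. Write $\varepsilon^*=\sup_{j\ge0}\varepsilon_j$. The neighborhoods (4.1) are defined by the experiment, while the covering balls are defined by the loss.

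THEOREM 3 (Symmetric convex sets). *If $\Theta$ is convex and $\Theta=-\Theta$, then the testimator of Theorem 1 satisfies*

$$
\frac{\varepsilon^*}{7}\le R(\Theta)\le\sup_{\mu\in\Theta}E\|\hat\mu_\nu-\mu\|\le2\,\Omega(\Theta)\le24\sum_{j\ge0}\varepsilon_j\le C\ln(2d)\,\varepsilon^*.
$$

In particular, $R(\Theta)\asymp\varepsilon^*$ whenever the numbers $\varepsilon_j$ decay geometrically on both sides of their maximum. In the unconstrained case, the two bounds correspond to the dual Sudakov and dual Dudley inequalities for $E\|z\|$ (see Pisier [21]).

COROLLARY 2. *Under the conditions of Theorem 3,*

$$
R(\Theta)\le R_{\rm sg}(\Theta)\le2\,\Omega(\Theta)\le C\ln(2d)\,\varepsilon^*\le7C\ln(2d)\,R(\Theta).
$$

*The factor $\ln(2d)$ can be replaced by $\sqrt{\ln(2d)}$ if $\|\cdot\|^2$ is a quadratic form. It can be replaced by $\ln\ln(16M)$ if $\|\cdot\|$ is the maximum of the absolute values of $M$ linear functionals.*

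The proof of Theorem 3 starts from a concealed vector and replaces it by its conditional mean on the cells of a covering. Convexity keeps the new vector in $\Theta$, and its distance from the old one is controlled by the covering radius. By (2.2), the mean on a cell of probability $p$ has image of length $O(\sqrt{\ln(4/p)})$ under $A$. This familiar estimate (compare Russo and Zou [25]) halves the radius of the neighborhood, so the step can be repeated.

4.3. *General convex sets.* Without symmetry, the set $\Theta-\Theta$ can be locally much richer than $\Theta$, and Theorem 1 may be wasteful. The characterization nevertheless persists.

THEOREM 4 (Convex sets). *For every compact convex $\Theta$,*

$$
\varepsilon^*/7\le R(\Theta)\le C\ln^5(4d)\,\varepsilon^*.
$$

The estimator used here is different. It is assembled from time-averaged posterior means, a form of the progressive mixture used by Yang and Barron [26]. The key fact is Lemma A.1: such an average is simultaneously close to *every* member of a given finite family of convex sets that contains the true parameter, with a bound free of the dimension.

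4.4. *Convex classes of densities.* The last argument is not specific to Gaussian noise. Let $\Theta$ be a convex set of densities with respect to a probability measure, and suppose that we observe $N$ independent draws from $\mu\in\Theta$. Let $\|\cdot\|$ be a seminorm of rank $d$ on the linear span of $\Theta$. Define $R(\Theta)$ and $\varepsilon^*$ as before, now with

$$
D(\mu,\mu')=Nh^2(\mu,\mu'),\qquad h^2(\mu,\mu')=1-\int\sqrt{\mu\mu'} .
$$

THEOREM 5 (Density estimation). *For every such class,*

$$
R(\Theta)\le C\ln^5(4dN)\,\varepsilon^*.
$$

*If all densities in $\Theta$ are bounded by $b$, then also*

$$
R(\Theta)\ge c\,\varepsilon^*/\ln(2bN).
$$

This extends the Hellinger modulus theory of Donoho and Liu [6], up to logarithmic factors, from one linear functional to any finite number of them in any norm. It applies, for instance, to estimating a mixing distribution on a finite grid in a transportation metric.

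**5. Examples.** We first specialize the results and then show that the logarithm in Theorem 3 and Corollary 2 is sharp.

5.1. *Functionals, regression and correlated noise.* For $d=1$, Theorem 4 gives $R(\Theta)\asymp\varepsilon_0$, the rate in [5].

Now let $\Theta$ be an $l_1$-ball, or any other symmetric convex set, and let $A$ be an arbitrary design matrix. No condition on its restricted eigenvalues is imposed. By Corollary 2, $\varepsilon^*$ determines the minimax risk for the coefficient vector within a factor of $C\sqrt{\ln(2n)}$ in the $l_2$-norm, and within $C\ln\ln(16n)$ in the $l_\infty$-norm. Taking $A=\Sigma^{-1/2}$ gives the same conclusions for normal means with any nonsingular covariance $\Sigma$.

5.2. *The limits of entropy.* Let $A=I$ and $\Theta=[-1,1]^n$. Split the coordinates into blocks $I_1,\ldots,I_L$ of sizes $|I_m|=4^m$, so that $L\asymp\ln n$. Put

$$
\|\mu\|_{\rm sum}=\sum_m4^{-m}\sum_{i\in I_m}|\mu_i|,\qquad
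\|\mu\|_{\max}=\max_m4^{-m}\sum_{i\in I_m}|\mu_i|.
$$

PROPOSITION 1. *For both norms, $\varepsilon^*\le5$ and $\varepsilon_j\ge1/16$ for $0\le j\le L-2$. For the first norm $R(\Theta)\ge cL$, while for the second $R(\Theta)\le1$.*

Thus each of the two bounds on $R(\Theta)$ in (1.3) can be attained while the other is off by a factor of order $\ln n$.

5.3. *Gaussian noise is not least favorable.* For the intrinsic loss and for linear functionals, Gaussian and sub-Gaussian noise lead to the same rates over symmetric convex sets. This fails for general losses.

PROPOSITION 2. *For every sufficiently large $n$, there are a compact symmetric convex set $\Theta\subset\mathbb R^n$ and a seminorm such that, with $A=I$,*

$$
R(\Theta)\le C,\qquad R_{\rm sg}(\Theta)\ge c\ln n .
$$

In this example, the energy in large blocks of coordinates reveals which linear functionals of the smaller blocks matter. An estimator can exploit this only if it knows enough about the noise distribution. Together with Corollary 2, the example shows that the supremum of $R_{\rm sg}(\Theta)/R(\Theta)$ over symmetric convex sets and seminorms on $\mathbb R^n$ is of exact order $\ln n$.

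**6. Concluding remarks.** We have shown that local entropy determines the minimax risk of convex estimation problems in any norm, up to logarithmic factors. For symmetric sets, the bound is attained by a single Bayesian test applied to the residuals.

Three limitations should be noted. First, the prior in Theorem 1 is obtained by duality, and we make no claim of computational efficiency. Efficient procedures for particular classes are given in [10, 11] and by Neykov [19]. Second, the exponent 5 in Theorems 4 and 5 is unlikely to be optimal. Third, convexity cannot be dropped from the entropy characterization. For the sum of the entries of a $k$-sparse normal mean with $k\le\sqrt n$, one has $\varepsilon^*\le C\sqrt k$, whereas the minimax error is at least of order $k$ (Collier, Comminges and Tsybakov [4]). For nonconvex sparse sets, our optimality result therefore concerns sub-Gaussian noise only.

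## APPENDIX

**A.1. Proof of Theorem 1.** Write $\Omega=\Omega(\Theta)$ and

$$
b_v(x)=e^{-|v|^2/2}\cosh\langle v,Ax\rangle .
$$

Let $V$ be the closed Euclidean ball about the origin of radius $2\max_{x\in S}|Ax|$. For $v\notin V$ we have $b_v\le1=b_0$ on $S$. Hence, for any probability measure $P$ on $S$,

$$
M(P):=\sup_v\int b_v\,dP=\max_{v\in V}\int b_v\,dP\ge1.
$$

Since $0\in S$ and $b_v(0)\le1$, the mixture $P/M(P)+(1-1/M(P))\delta_0$ satisfies (2.2). Therefore $\int\|x\|\,dP\le\Omega M(P)$. Equivalently,

$$
\max_P\min_{v\in V}\int\bigl(\|x\|-\Omega b_v(x)\bigr)\,dP(x)\le0.
$$

The integrand is continuous on the compact set $S\times V$. By the minimax theorem, there is a probability measure $\nu$ on $V$ such that $\|x\|\le\Omega\int b_v(x)\,\nu(dv)$ for all $x\in S$. Symmetrizing $\nu$ gives (3.1).

Put $x=(\hat\mu_\nu-\mu)/2\in S$. Then $Ax=\frac12z+\frac12(A\hat\mu_\nu-y)$. The function $B_\nu$ is convex and even, so

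$$
B_\nu(Ax)\le\tfrac12B_\nu(z)+\tfrac12B_\nu(y-A\hat\mu_\nu)\le B_\nu(z). \tag{A.1}
$$

Thus $\|\hat\mu_\nu-\mu\|\le2\Omega B_\nu(z)$, and $EB_\nu(z)\le1$ completes the proof. □

**A.2. Proof of Corollary 1.** By Markov's inequality, $B_\nu(z)\le1/\alpha$ with probability at least $1-\alpha$. On this event $\hat\mu\in\Theta_k$. Put $x=(\hat\mu-\mu)/2$. Convexity gives $B_\nu(Ax)\le1/\alpha$, as in (A.1).

By Jensen's inequality,

$$
B_{\nu_k^{(s)}}(r)=\int\Bigl(e^{\langle v,r/\sqrt s\rangle-|v|^2/2}\Bigr)^s\nu_k(dv)\ge B_{\nu_k}(r/\sqrt s)^s.
$$

Take $s=\lceil\ln(1/(\alpha\pi(k)))\rceil$. Then $B_{\nu_k}(Ax/\sqrt s)\le2(\alpha\pi(k))^{-1/s}\le2e$. Since $\Theta_k$ is star-shaped, $x/\sqrt s\in(\Theta_k-\Theta_k)/2$. Now (3.1) gives $\|\hat\mu-\mu\|\le4e\sqrt s\,\Omega(\Theta_k)$. □

**A.3. Proof of Theorem 2.** The first inequality follows from Theorem 1. For the second, let $U$ be concealed. We claim that

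$$
E\cosh\langle v,AU\rangle\le e^{9|v|^2/2}\qquad\text{for all }v.
$$

For $|v|\ge1$ this follows at once from (2.2). For $|v|\le1$, use $\cosh(ta)-1\le t^2(\cosh a-1)$, $0\le t\le1$. This bounds the left-hand side by $1+(2\sqrt e-1)|v|^2$, which proves the claim.

Let $U'=\pm U/(3\kappa)$, with an independent uniform sign. Then $U'\in\Theta'$ and $AU'$ is sub-Gaussian. Every estimator satisfies

$$
E\|U'\|\le E\|\tilde\mu(AU')\|+E\|\tilde\mu(AU')-U'\|. \tag{A.2}
$$

The first term is its risk at $\mu=0$ with noise $AU'$. The second is an average of its risks at points of $\Theta'$ with zero noise. Hence $E\|U\|\le6\kappa R_{\rm sg}(\Theta')$. □

**A.4. Proof of the lower bounds in Theorems 3–5.** Consider first the model (1.1). If $D(\mu,\mu')\le1$, the average error probability of any test between $\mu$ and $\mu'$ is at least $\Phi(-1/2)$. Thus $R(\Theta)\ge\Phi(-1/2)\varepsilon_0/2\ge\varepsilon_0/7$.

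Let $j\ge1$ and $\varepsilon<\varepsilon_j$. Some set (4.1) contains more than $e^{4^j}$ points at pairwise distances greater than $\varepsilon$. The Kullback–Leibler divergence of each of them from $\mu_0$ is at most $4^j/2$. By Fano's inequality, the average probability of misidentifying the point is at least

$$
1-\frac{4^j/2+\ln2}{4^j}>0.32 .
$$

Hence $R(\Theta)\ge0.16\,\varepsilon\ge\varepsilon/7$.

In both models $D$ is jointly convex. Consequently,

$$
D(\mu_0+s(\mu-\mu_0),\mu_0)\le sD(\mu,\mu_0),\qquad0\le s\le1. \tag{A.3}
$$

In the density model, take separated points as above and shrink them toward $\mu_0$ by the factor $s=c/\ln(2bN)$. Put $g=(1-s/N)\mu_0+s/N$. Each shrunken density $f$ satisfies

$$
h^2(f,g)\le4s\,4^j/N,\qquad f/g\le bN/s.
$$

We use the inequality $KL(f,g)\le2(2+\ln\sup f/g)\,h^2(f,g)$ (Birgé and Massart [3], Lemma 5). For small $c$ it gives $N\,KL(f,g)\le4^j/2$. Fano's inequality now yields $R(\Theta)\ge s\varepsilon_j/7$.

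For $j=0$, shrink a pair of points by the same factor. Their joint distributions are then within total variation distance $\sqrt{2s}$, so $R(\Theta)\ge cs\varepsilon_0$. □

**A.5. Proof of Theorem 3 and Corollary 2.** Here $S=\Theta$. By Theorem 1 and Section A.4, it remains to bound $\Omega(\Theta)$ and $\sum_j\varepsilon_j$. We shall use the bound

$$
\|x\|\le\varepsilon_0\max(1,|Ax|),\qquad x\in\Theta, \tag{A.4}
$$

which follows by shrinking $x$ toward the origin.

Suppose that $U_j$ is concealed and that $|AU_j|\le6\cdot2^j$ almost surely, where $j\ge1$. Then $U_j/6$ belongs to the set (4.1) with $\mu_0=0$. Hence the range of $U_j$ can be partitioned into at most $e^{4^j}$ Borel cells, each contained in a ball of radius $6\varepsilon_j$. An arbitrarily small increase of this radius, if needed, does not affect the argument.

Let $W_j$ be the cell containing $U_j$, and put $\bar U_j=E(U_j\mid W_j)$. By convexity and Jensen's inequality, $\bar U_j$ takes values in $\Theta$, is concealed, and satisfies

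$$
|A\bar U_j|\le6\cdot2^j,\qquad\|U_j-\bar U_j\|\le12\varepsilon_j .
$$

Call a cell rare if its probability is below $e^{-2\cdot4^j}$. The rare cells have total probability at most $e^{-4^j}$. Define $U_{j-1}=0$ on the rare cells and $U_{j-1}=\bar U_j$ on the others. Then $U_{j-1}$ is concealed, and by (A.4),

$$
E\|\bar U_j-U_{j-1}\|\le6\cdot2^je^{-4^j}\varepsilon_0 .
$$

Let $u$ be the value of $\bar U_j$ on a cell of probability $p\ge e^{-2\cdot4^j}$. Applying (2.2) with $v=Au$ gives $pe^{|Au|^2}/2\le2e^{|Au|^2/2}$. Thus

$$
|Au|^2\le2\ln(4/p)\le9\cdot4^j .
$$

This shows that $|AU_{j-1}|\le6\cdot2^{j-1}$, so the construction can be repeated.

Since $\Theta$ is compact, any concealed $U$ can serve as $U_j$ for some large $j$. The construction ends with $\|U_0\|\le6\varepsilon_0$. As $6\sum_{j\ge1}2^je^{-4^j}<1$, we obtain

$$
E\|U\|\le7\varepsilon_0+E\Bigl\|\sum_{j\ge1}(U_j-\bar U_j)\Bigr\|\le7\varepsilon_0+12\sum_{j\ge1}\varepsilon_j . \tag{A.7}
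$$

Next, by convexity, the set (4.1) at level $j+1$ lies in the dilation by a factor of 2, about $\mu_0$, of the set at level $j$. A ball of radius $2\varepsilon$ can be covered by $9^d$ balls of radius $\varepsilon/2$. If $j\ge1$ and $4^j\ge d$, then $9^de^{4^j}\le e^{4^{j+1}}$, and therefore $\varepsilon_{j+1}\le\varepsilon_j/2$. It follows that $\sum_j\varepsilon_j\le C\ln(2d)\varepsilon^*$. This proves Theorem 3 and the first assertion of Corollary 2.

Suppose that $\|\cdot\|^2$ is a quadratic form. For $i<j$, the difference $U_i-\bar U_i$ is a function of $W_j$, while $E(U_j-\bar U_j\mid W_j)=0$. The differences are therefore orthogonal, and the last sum in (A.7) can be replaced by

$$
\Bigl(\sum_{j\ge1}\varepsilon_j^2\Bigr)^{1/2}\le C\sqrt{\ln(2d)}\,\varepsilon^*.
$$

Finally, let $\|x\|=\max_{i\le M}|t_i(x)|$. Replace $U$ by its conditional mean given the index and the sign that attain this maximum. This does not decrease $E\|U\|$, and the new vector takes at most $2M$ values. The construction never increases the number of values. Whenever $e^{4^j}\ge2M$, we can take the individual values as cells, so that $U_j=\bar U_j$. At most $C\ln\ln(16M)$ terms remain in (A.7). □

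**A.6. Proof of the upper bounds in Theorems 4 and 5.** We use two published results.

The first is Le Cam's minimax theorem [14]. For a dominated experiment with a compact action space and a bounded continuous loss, the minimax risk is the supremum of the Bayes risks over finitely supported priors. We apply it in the $d$-dimensional quotient by the kernel of $\|\cdot\|$. It is therefore enough to fix a finitely supported prior and construct an estimator with small Bayes risk.

The second is a theorem of E. Milman [17]. For symmetric convex bodies $K,T\subset\mathbb R^d$, let $\mathcal N(K,T)$ be the least number of translates of $T$ that cover $K$, and let $^\circ$ denote polarity. The theorem implies that, with an absolute constant $C_1\ge1$,

$$
\ln\mathcal N\bigl(T^\circ,\,C_1\ln(4d)\,K^\circ\bigr)\le C_1\ln^2(4d)\,\ln\mathcal N(K,T). \tag{A.8}
$$

In the Gaussian model, randomization lets us replace $y$ by the process $Y_s=sA\mu+W_s$, $0\le s\le1$, where $W$ is a standard Brownian motion. A *fraction $\tau$ of the data* means the increments of $Y$ over an interval of length $\tau$ or, in the density model, $\tau N$ of the draws.

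LEMMA A.1. *Let $\mu$ have a finitely supported prior, let $\mathcal C_1,\ldots,\mathcal C_M$ be convex subsets of $\Theta$, and let $0<\delta<1$. From a fraction $\tau$ of the data one can compute $\bar\mu\in\Theta$ with the following property. With probability at least $1-\delta$, every $\mathcal C_i$ that contains $\mu$ also contains a point $\mu'$ with*

$$
D(\mu',\bar\mu)\le8\tau^{-1}\ln(M/\delta).
$$

PROOF. Fix $i$ such that $\mathcal C_i$ has prior probability $p>0$. Let $m_s$ be the posterior mean at time $s$. Let $m_s^i\in\mathcal C_i$ be the posterior mean under the prior conditioned on $\mathcal C_i$. Let $F$ and $F^i$ be the marginal densities of the data under the two priors. Then $pF^i\le F$ and $p\le1$, so

$$
pF^i\le\sqrt{FF^i}. \tag{A.9}
$$

In the Gaussian model, take densities with respect to Wiener measure. Itô's formula gives

$$
\ln F=\int_0^\tau\langle Am_s,dY_s\rangle-\frac12\int_0^\tau|Am_s|^2ds,
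$$

and likewise for $F^i$. Put $Q=\frac18\int_0^\tau D(m_s,m_s^i)\,ds$. By the parallelogram identity, $\sqrt{FF^i}\,e^Q$ is the stochastic exponential of the bounded integrand $A(m_s+m_s^i)/2$. It therefore integrates to one.

In the density model, $F$ and $F^i$ are the products of the predictive densities $m_s$ and $m_s^i$, $s=0,\ldots,\tau N-1$. Put $Q=\sum_sh^2(m_s,m_s^i)$. Integrating out one observation at a time and using $(1-h^2)e^{h^2}\le1$ shows that $\sqrt{FF^i}\,e^Q$ integrates to at most one.

In either model, (A.9) gives

$$
P(\mu\in\mathcal C_i,\ Q\ge u)=\int_{\{Q\ge u\}}pF^i\le e^{-u}.
$$

Take $u=\ln(M/\delta)$ and apply a union bound over $i$. Let $\bar\mu$ and $\mu'$ be the time averages of $m_s$ and $m_s^i$. Then $\mu'\in\mathcal C_i$, and joint convexity of $D$ gives $D(\mu',\bar\mu)\le8Q/\tau$. □

*Setup.* We may assume that $0<\varepsilon^*<\infty$. Put $\lambda=\ln(4d)$ in the Gaussian model and $\lambda=\ln(4dN)$ in the density model. Let $T_0$ be a $1/2$-net of the dual unit ball that contains zero and has at most $e^{2d}$ elements. Then

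$$
\|x\|\le2\max_{t\in T_0}|t(x)|.
$$

Put $\rho_\ell=2^{1-\ell}d$, and let $L$ be the first $\ell\ge0$ with $\rho_\ell\le32C_1\lambda^2$. Then $L+2\le C\lambda$. Divide the data into $L+2$ equal parts, discarding any remainder in the density model. In that model, (A.3) shows that $\Theta$ has $\|\cdot\|$-diameter at most $N\varepsilon_0$. The case $N<L+2$ is therefore trivial.

*A pilot estimate.* We first obtain numbers $a_t$, $t\in T_0$, such that

$$
Z=\max_{t\in T_0}|a_t-t(\mu)|\quad\text{satisfies}\quad EZ^2\le(G\varepsilon^*)^2,\qquad G=e^{C\lambda}.
$$

Fix $\mu_0\in\Theta$. In the density model, take $a_t=t(\mu_0)$.

In the Gaussian model, $t(x)\le\varepsilon_0+\varepsilon_0|Ax|$ for all $x\in\Theta-\Theta$. The minimax theorem gives a vector $g_t$ with $|g_t|\le\varepsilon_0$ and

$$
|t(x)-\langle g_t,Ax\rangle|\le\varepsilon_0\qquad\text{for all }x\in\Theta-\Theta,
$$

as in [5]. The first part of the data supplies $y'\sim N(A\mu,(L+2)I)$. Take $a_t=t(\mu_0)+\langle g_t,y'-A\mu_0\rangle$. The Gaussian maximal inequality gives $EZ^2\le Cd\lambda\varepsilon_0^2$.

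Put $\delta=G^{-2}$ and $\Delta=G^2\varepsilon^*$. Then $P(Z>\Delta)\le\delta$.

*The stages $\ell=0,\ldots,L$.* At stage $\ell$ we are given a set $T_\ell\subset T_0$ that contains zero, has at most $e^{\rho_\ell}$ elements, and is determined by the preceding data.

For each pair $t,t'\in T_\ell$, cover $[a_t-a_{t'}-2\Delta,\ a_t-a_{t'}+2\Delta]$ by intervals of length $\varepsilon^*$. The preimages of these intervals under $t-t'$ are convex subsets of $\Theta$, which we call slabs. There are at most $e^{2\rho_\ell+C\lambda}$ slabs.

Apply Lemma A.1 to the slabs, using the next part of the data and the current posterior as the prior. We obtain $\bar\mu_\ell\in\Theta$ such that, with probability at least $1-\delta$, every slab containing $\mu$ meets

$$
K_\ell=\{\mu'\in\Theta:D(\mu',\bar\mu_\ell)\le C\lambda\max(\rho_\ell,\lambda^2)\}.
$$

We next construct a map $\psi_\ell:T_\ell\to T_\ell$ such that

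$$
\sup_{x\in K_\ell-K_\ell}|(t-\psi_\ell t)(x)|\le C\lambda^4\varepsilon^*,\qquad t\in T_\ell. \tag{A.10}
$$

For $\ell=L$, take $\psi_L=0$. By (A.3), the diameter of $K_L$ is at most $C\lambda^3\varepsilon_0$, so (A.10) holds.

For $\ell<L$, choose $j\ge1$ with

$$
4^j\le\frac{\rho_\ell}{8C_1\lambda^2}<4^{j+1}.
$$

By (A.3), $K_\ell$ can be covered by $e^{4^j}$ balls of radius $C\lambda^3\varepsilon^*$. Hence $K_\ell-K_\ell$, enlarged by a ball of radius $\varepsilon^*$, can be covered by $e^{2\cdot4^j}$ balls of radius $C\lambda^3\varepsilon^*$.

Apply (A.8) to the closure of this enlarged set in the quotient space. It shows that the dual unit ball is a union of at most $e^{\rho_\ell/4}$ pieces, each of diameter at most $C\lambda^4\varepsilon^*$ in the seminorm $t\mapsto\sup_{x\in K_\ell-K_\ell}|t(x)|$. Choose one element of $T_\ell$ from each piece that meets $T_\ell$. Let $\psi_\ell$ send each $t$ to the element chosen from its piece. This gives (A.10).

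Set $T_{\ell+1}=\psi_\ell(T_\ell)\cup\{0\}$. It has at most $e^{\rho_\ell/4}+1\le e^{\rho_{\ell+1}}$ elements.

*The estimator.* Let $\mathcal E$ be the event that $Z\le\Delta$ and that all the applications of Lemma A.1 succeed. Then $P(\mathcal E^c)\le(L+2)\delta$.

On $\mathcal E$, some slab for the pair $(t,\psi_\ell t)$ contains both $\mu$ and a point of $K_\ell$. Since $\bar\mu_\ell\in K_\ell$, (A.10) yields

$$
|(t-\psi_\ell t)(\mu-\bar\mu_\ell)|\le\varepsilon^*+C\lambda^4\varepsilon^*,\qquad t\in T_\ell .
$$

For $t\in T_0$, put $t_0=t$ and $t_{\ell+1}=\psi_\ell t_\ell$, so that $t_{L+1}=0$. Let $\hat a_t$ be the sum

$$
\sum_{\ell=0}^L(t_\ell-t_{\ell+1})(\bar\mu_\ell),
$$

truncated to the interval $[a_t-\Delta,a_t+\Delta]$. By telescoping, $\max_t|\hat a_t-t(\mu)|\le C\lambda^5\varepsilon^*$ on $\mathcal E$.

On $\mathcal E^c$ this maximum is at most $Z+\Delta$. By the Cauchy–Schwarz inequality,

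$$
E(Z+\Delta)1_{\mathcal E^c}\le G\varepsilon^*\sqrt{(L+2)\delta}+(L+2)\Delta\delta\le2(L+2)\varepsilon^*.
$$

Finally, choose $\hat\mu\in\Theta$ that minimizes $\max_t|\hat a_t-t(\hat\mu)|$ to within $\varepsilon^*$. Then

$$
\|\hat\mu-\mu\|\le4\max_t|\hat a_t-t(\mu)|+2\varepsilon^*,
$$

so the Bayes risk is at most $C\lambda^5\varepsilon^*$. □

**A.7. Proof of Proposition 1.** Since $\|\cdot\|_{\max}\le\|\cdot\|_{\rm sum}$, it suffices to bound $\varepsilon_j$ from above for the first norm and from below for the second. The Cauchy–Schwarz inequality gives $\varepsilon_0\le1$.

Let $j\ge1$ and $|\mu-\mu_0|\le2^j$. On the blocks $m\ge j-1$, approximate $\mu$ by $\mu_0$. The total error is at most $\sum_{m\ge j-1}2^{j-m}\le4$. On each block $m\le j-2$, round every coordinate to one of $2^{j-m}$ values. The total error is at most $\sum_{m\le j-2}2^{m-j}\le1/2$. The logarithm of the number of approximants is at most $\ln2\sum_{i\ge2}i\,4^{j-i}\le4^j$. Thus $\varepsilon_j\le5$.

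By the Varshamov–Gilbert bound, there are at least $e^{2\cdot4^j}$ vectors with entries $\pm1/4$ on $I_{j+2}$, and zero elsewhere, any two of which differ in at least a quarter of that block. They have Euclidean norm $2^j$ and pairwise $\|\cdot\|_{\max}$-distances at least $1/8$. Hence $\varepsilon_j\ge1/16$ for $1\le j\le L-2$. The vector equal to $1/2$ on $I_1$ shows that $\varepsilon_0\ge1/2$.

Under the uniform prior on $\{-1,1\}^n$, the Bayes absolute error in each coordinate is $2\Phi(-1)$. This gives $R(\Theta)\ge cL$ for the first norm. The zero estimator gives $R(\Theta)\le1$ for the second. □

**A.8. Proof of Proposition 2.** Let $L$ be large and put $r_\ell=64^{\ell+1}L$. A *node* of depth $\ell\le L$ is a sequence $a=(u_1,\ldots,u_\ell)$ with $u_i\in\{-1,1\}^{r_i}$. There are at most $e^{r_\ell}$ such nodes. Nodes of depth $L$ are *leaves*, and $a|k$ denotes the prefix of $a$ of depth $k$.

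Take disjoint sets of coordinates $I_1,\ldots,I_L$ with $|I_m|=2^{m-1}r_m$. This requires at most $64L\cdot128^L$ coordinates, so we can take $L\asymp\ln n$.

*The supports.* Put $E_m(\varnothing)=I_m$. For each node $a$ of depth $1\le\ell<m$, let $E_m(a)$ be a uniformly random half of the set assigned to its parent, chosen independently. Thus $|E_m(a)|=2^{m-1-\ell}r_m$.

Suppose that $a$ and $a'$ have depth $\ell$ and that their longest common prefix has depth $\ell-h$, where $h\ge1$. Then $H=|E_m(a)\cap E_m(a')|$ is hypergeometric with mean $2^{m-\ell-h-1}r_m$. Comparison with sampling with replacement (Hoeffding [8]) gives $Ee^H\le e^{2EH}$. By a union bound, we can fix the sets so that for all such $m,a,a'$,

$$
|E_m(a)\cap E_m(a')|\le2^{m-\ell-h}r_m+3r_\ell. \tag{A.11}
$$

*The set and the seminorm.* For a leaf $w=(u_1,\ldots,u_L)$, let $x_w^m$ be the vector that has the entries $u_m$ on $E_m(w|m-1)$ and is zero elsewhere. It depends only on $w|m$. Put $x_w=\sum_mx_w^m$ and define

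$$
\Theta={\rm conv}\{\pm x_w\},\qquad\|\mu\|=\max_w\sum_{m=1}^L\frac{|\langle x_w^m,\mu\rangle|}{r_m}.
$$

If $w$ is a uniformly random leaf, successive conditioning shows that $x_w$ is sub-Gaussian. Since $\|x_w\|\ge L$, (A.2) gives $R_{\rm sg}(\Theta)\ge L/2$.

*Screening under Gaussian noise.* Write $\mu=\sum_wc_wx_w$ with $\sum_w|c_w|\le1$. The *weight* of a node is the sum of $|c_w|$ over the leaves that extend it.

For $g\ge3$, $4g<m\le L$ and a node $a$ of depth $m-g$, put

$$
e_m(a)=\sum_{i\in E_m(a)}\mu_i^2,\qquad\hat e_m(a)=\sum_{i\in E_m(a)}(y_i^2-1).
$$

Since $|\mu_i|\le1$, the Gaussian and chi-squared tail bounds show that, with probability at least $1-4e^{-2r_{m-g}}$,

$$
|\hat e_m(a)-e_m(a)|\le7\sqrt{2r_{m-g}|E_m(a)|}=7r_m32^{-g/2}\le2^{-g-1}r_m. \tag{A.12}
$$

These bounds hold simultaneously with probability at least $1-4L^2e^{-r_1}$. Assume that they do.

Whenever $\hat e_m(a)\ge2^{-g}r_m$, *mark* the node $a'=a|(m-4g)$ and all its prefixes. In that case $e_m(a)\ge2^{-g-1}r_m$. On the other hand, Jensen's inequality gives

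$$
e_m(a)\le\sum_w|c_w|\,|E_m(a)\cap E_m(w|m-1)|.
$$

Each intersection has at most $r_m$ elements. If $w$ does not extend $a'$, apply (A.11) to $a$ and $w|(m-g)$, with $h\ge3g+1$. The intersection then has at most $2^{-g-2}r_m$ elements. Therefore $a'$ has weight at least $2^{-g-2}\ge2^{-L}$.

So every marked node belongs to a fixed collection, depending only on the coefficients $c_w$, with at most $2^L$ nodes of each depth. With probability at least $1-2L2^Le^{-4L}$, every node $w|m$ in this collection satisfies

$$
|\langle x_w^m,z\rangle|\le\sqrt{8Lr_m}. \tag{A.13}
$$

*The estimator.* For a leaf $w$, let $J$ be the depth of its deepest marked prefix, with $J=0$ if there is none. Put $\hat a_{w,m}=\langle x_w^m,y\rangle$ for $m\le J$, and $\hat a_{w,m}=0$ for $m>J$. By (A.13), the errors for $m\le J$, divided by $r_m$, sum to at most one.

For $m>J$, put $g=\lfloor(m-J-1)/4\rfloor$. If $g\ge3$, then $\hat e_m(w|m-g)<2^{-g}r_m$, because otherwise the prefix of depth $m-4g>J$ would be marked. By (A.12) and the Cauchy–Schwarz inequality,

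$$
|\langle x_w^m,\mu\rangle|\le\sqrt{r_m\,e_m(w|m-g)}\le2^{(1-g)/2}r_m.
$$

If $g<3$, use $|\langle x_w^m,\mu\rangle|\le r_m$. Each value of $g$ occurs for at most four values of $m$, so

$$
\max_w\sum_m\frac{|\hat a_{w,m}-\langle x_w^m,\mu\rangle|}{r_m}\le C.
$$

Let $\hat\mu$ minimize the left-hand side over $\Theta$. Then $\|\hat\mu-\mu\|\le2C$ when (A.12) and (A.13) hold. The complementary event has probability at most $1/L$, and the loss never exceeds $2L$. Hence $R(\Theta)\le C$. □
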